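\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\RG}{R\Gamma}
\newcommand{\an}{\mathrm{an}}

\title{On the rational homotopy types of simply connected\\ smooth proper rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over any non-archimedean field of characteristic $0$, we show that every simply connected finite complex is rationally a retract of a simply connected smooth proper rigid space. This holds both for the Berkovich space and for $\ell$-adic cochains, for all primes $\ell$. Such spaces therefore need not be formal, and they can carry non-trivial Massey products of every order. The smallest dimension of a non-formal one is $4$. The main step is to realize a given rational homotopy type as a retract of the quotient of a nilmanifold by a finite group.
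\end{abstract}

\section{Introduction}
Let $K$ be a field of characteristic $0$ which is complete for a non-trivial non-archimedean absolute value, for instance $\Q_p$, and let $C$ be its completed algebraic closure. Call a rigid space $\X$ over $K$ \emph{simply connected} if $\X_C$ is connected and all its finite \'etale coverings are trivial. The \'etale cochains $\RG(\X_C,\Q_\ell)$ and the cochains $\RG(|\X_C|,\Q)$ of the Berkovich space are commutative differential graded algebras, well defined up to quasi-isomorphism. Such an algebra is \emph{formal} if it is quasi-isomorphic to its cohomology.

If $\X$ is smooth and projective, then $\RG(\X_C,\Q_\ell)$ is formal by \cite{DGMS}. We ask whether formality survives when ``projective'' is replaced by ``proper and simply connected'', and more generally which rational homotopy types can be found in such spaces.

\medskip
\noindent\textbf{Theorem} (Theorem \ref{main1}, Corollary \ref{massey}, Theorem \ref{main2}).
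{\itshape
\begin{enumerate}
\item For every simply connected finite CW complex $S$ there is a simply connected smooth proper rigid space $\X$ over $K$ such that the algebra $\RG(S,\Q)$ is a retract of $\RG(|\X_C|,\Q)$, and $\RG(S,\Q_\ell)$ is a retract of $\RG(\X_C,\Q_\ell)$ for every prime $\ell$. In particular, non-trivial Massey products of every order occur.
\item For any prime $\ell$, a simply connected smooth proper rigid space $\X$ of dimension $d$ with non-formal $\RG(\X_C,\Q_\ell)$ exists if and only if $d\ge 4$.
\end{enumerate}}

The prime $\ell$ may be equal to the residue characteristic.

The closest earlier work is that of Petrov and Zavyalov \cite{PZ}. They prove formality for smooth proper rigid spaces over $p$-adic fields which satisfy the weight-monodromy conjecture, and they construct non-formal smooth proper surfaces. By the second part of the theorem, a surface of this kind is never simply connected, and we know of no earlier simply connected example in any dimension.

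For symplectic manifolds, the corresponding formality problem was solved by Babenko and Taimanov \cite{BT} and, in the smallest dimension, by Fern\'andez and Mu\~noz \cite{FM}. For compact complex manifolds, examples come from torus bundles over toric varieties \cite{DS}. The direct rigid analogues of those bundles have infinite cyclic coverings, so they do not answer our question. Every finite connected complex is the dual complex of a normal crossing variety \cite{Ko2}, but that construction does not give a smooth proper generic fiber.

The proof has three steps. In \S\ref{sec-lie} we attach to $S$ a nilpotent Lie algebra $\m$ with an action of a finite group $G$, such that $\RG(S,\Q)$ is a retract of the invariant cochains $C^*(\m)^G$. This may be viewed as a rational, virtually nilpotent counterpart of a theorem of Leary and Nucinkis \cite{LN}. The computation is in the style of Gelfand--Fuks cohomology \cite{Fu}. In \S\ref{sec-cov} we study coverings of a resolved quotient. Killing the fundamental group of a nilmanifold by such a quotient is also the method of \cite{FM}. In \S\ref{sec-real} we let a lattice of $\exp\m$ act on an algebraic torus, and we compute the coverings and the cochains of the resulting rigid space from those of the torus. The bound on the dimension is proved in \S\ref{sec-dim} by a separate construction.

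\bigskip
\noindent\textbf{Notation and Conventions}\quad
Sans serif letters stand for rigid spaces. We put
\[
\RG(-,\Q_\ell)=\bigl(R\varprojlim_k\RG(-,\Z/\ell^k)\bigr)[1/\ell]
\]
and trivialize Tate twists over $C$. Cochains are $E_\infty$-algebras. Over a field of characteristic $0$ these have the same homotopy theory as commutative differential graded algebras, which we simply call \emph{algebras}. Retracts are taken in the homotopy category of algebras. Homotopy invariants under a group $G$ are written $(-)^{hG}$.

\section{Nilpotent Lie algebras}\label{sec-lie}
\subsection{}
This section is purely algebraic, and the ground field is $\Q$. Fix an integer $m\ge 2$.

\subsection{}
Let $\g=\bigoplus_{k\ge1}\g^{-k}$ be a differential graded Lie algebra with finite-dimensional pieces and with differential $\delta$ of degree $1$. Its Chevalley--Eilenberg algebra $C^*(\g)$ is freely generated by the duals $(\g^{-k})^\vee$, placed in degree $k+1$. For a finite-dimensional algebra $A$, the morphisms $C^*(\g)\to A$ correspond to the elements $a\in A\otimes\g$ of degree $1$ which satisfy the Maurer--Cartan equation
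\[
da+\delta a+\tfrac12[a,a]=0.
\]

Give $(\g^{-k})^\vee$ the \emph{weight} $k$. The differential of $C^*(\g)$ does not lower weights. Hence the monomials of weight $>m$ span a differential ideal. We denote the quotient by $B_m(\g)$.

\subsection{Lemma}\label{model}
{\itshape Let $S$ be a simply connected finite CW complex of dimension $\le m$. There is a $\g$ as above, with $\dim\g^{-1}\ge m+2$, such that $\RG(S,\Q)$ is a retract of $B_m(\g)$.}

\begin{proof}
By \cite{Qu} (see \cite[\S24]{FHT}) there is a $\g$ such that $A=C^*(\g)$ is quasi-isomorphic to $\RG(S,\Q)$. We can make $\g^{-1}$ large by adding an acyclic abelian summand in degrees $-2$ and $-1$. Let $J$ be the sum of $A^{>m}$ and a complement of the cocycles in $A^m$. It is an acyclic differential ideal, and it contains every monomial of weight $>m$. So the quasi-isomorphism $A\to A/J$ factors through $B_m(\g)$.
\end{proof}

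\subsection{}\label{construction}
Let $\Omega$ be the algebra of polynomial differential forms in $x_1,\dots,x_m$. We grade it by $\Z^m$, giving both $x_i$ and $dx_i$ the \emph{multidegree} $e_i$. The group $G=\{\pm1\}^m\rtimes\SG_m$ of signed permutations acts on $\Omega$, and so do the derivations $\partial_i=\partial/\partial x_i$. Put
\[
\z=\Bigl\{v\in\bigoplus_{k=1}^m\Omega^k\otimes\g^{-k}\Bigm|(d_\Omega+\delta)v=0\Bigr\}.
\]
These are the cocycles of degree $0$ in the differential graded Lie algebra $\Omega\otimes\g$. Thus $\z$ is an ordinary Lie algebra, graded by the non-zero elements of $\Z_{\ge0}^m$.

For a non-empty subset $I\subset\{1,\dots,m\}$, let $\z_I$ be the part of multidegree $\sum_{i\in I}e_i$. Let $\n$ be the Lie subalgebra generated by all the $\z_I$. The space $\bigoplus_I\z_I$ is stable under $G$ and the $\partial_i$, so $\n$ is stable as well. We define
\[
\m=\n\rtimes\bigoplus_{i=1}^m\Q\,\partial_i ,
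\]
and give $\partial_i$ the multidegree $-e_i$.

\subsection{Lemma}\label{props}
{\itshape The Lie algebra $\m$ is finite-dimensional and nilpotent. Moreover:
\begin{enumerate}
\item it has an invertible derivation $D$ which commutes with $G$;
\item it has a finite $G$-stable generating set, each member of which is sent to its negative by an involution in $G$;
\item every $g\ne1$ in $G$ has at least $\dim\g^{-1}$ eigenvalues $\ne 1$ on $\m$, counted with multiplicity.
\end{enumerate}}

\begin{proof}
Let $F^k\subset\n$ consist of the elements which involve only forms of degree $\ge k$. Then $F^1=\n$, $F^{m+1}=0$ and $[F^j,F^k]\subset F^{j+k}$. So $\n$ is nilpotent and finitely generated, hence finite-dimensional. An element of $\m$ maps $\m$ into $\n$. It acts on each $F^k/F^{k+1}$ as a linear combination of the $\partial_i$, which is nilpotent. By Engel's theorem, $\m$ is nilpotent.

For (1), let $D$ act in multidegree $(\mu_1,\dots,\mu_m)$ as multiplication by $\sum\mu_i$. For (2), take the $G$-orbits of the $\partial_i$ and of bases of the $\z_I$. For (3), note that $\bigoplus_i\z_{\{i\}}=\bigoplus_i dx_i\otimes\g^{-1}$ is a sum of $\dim\g^{-1}$ copies of a faithful representation.
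\end{proof}

\subsection{Proposition}\label{key}
{\itshape The algebra $B_m(\g)$ is a retract of $C^*(\m)^G$.}

\medskip
We prove this after two lemmas. Write
\[
C^*(\m)=\textstyle\bigwedge\n^\vee\otimes\bigwedge(\alpha_1,\dots,\alpha_m),
\]
with $\alpha_i$ dual to $\partial_i$. For $I=\{i_1<\dots<i_k\}$ put $dx_I=dx_{i_1}\cdots dx_{i_k}$ and $\alpha_I=\alpha_{i_1}\cdots\alpha_{i_k}$. For $\xi\in(\g^{-k})^\vee$, let $\theta_{\xi,I}\in\n^\vee$ be the linear form which applies $\xi$ to the coefficient of $dx_I$ at $x=0$. It lies in $\z_I^\vee$. Put
\[
y_{\xi,I}=\theta_{\xi,I}\,\alpha_I\in C^{k+1}(\m).
\]
Reordering $I$ changes both factors by the same sign. Hence $s\in\SG_m$ sends $y_{\xi,I}$ to $y_{\xi,s(I)}$.

\subsection{Lemma}\label{phi}
{\itshape There is a morphism of algebras $\varphi\colon B_m(\g)\to C^*(\m)$ with $\varphi(\xi)=\pm\sum_{|I|=k}y_{\xi,I}$ for $\xi\in(\g^{-k})^\vee$, where the sign depends only on $k$.}

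\begin{proof}
Put $A=C^*(\m)$, and let $\Theta\in\n^\vee\otimes\n$ be the tautological element. The differential of $A$ is given by
\begin{equation}\label{mc}
d_A\alpha_i=0,\qquad d_A\Theta+\sum_i\alpha_i\,\partial_i\Theta+\tfrac12[\Theta,\Theta]=0 .
\end{equation}
Regard $\Theta$ as an element of degree $1$ of $A\otimes\Omega\otimes\g$. Since $\n$ consists of cocycles,
\begin{equation}\label{closed}
\sum_i dx_i\,\partial_i\Theta+\delta\Theta=0 .
\end{equation}
Let $\varepsilon\colon A\otimes\Omega\to A$ be the $A$-linear ring homomorphism with $x_i\mapsto0$ and $dx_i\mapsto-\alpha_i$. It commutes with $d_A$, because the $\alpha_i$ are closed. Put $a=\varepsilon(\Theta)\in A\otimes\g$. By \eqref{closed} we have $\delta a=\sum_i\alpha_i\,\varepsilon(\partial_i\Theta)$. Applying $\varepsilon$ to \eqref{mc} therefore gives
\[
d_Aa+\delta a+\tfrac12[a,a]=0.
\]
The corresponding morphism $C^*(\g)\to A$ has the stated values on generators. In the image of a monomial of weight $j$, every term contains $j$ of the $\alpha_i$. So this image vanishes for $j>m$.
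\end{proof}

\subsection{Lemma}\label{sign}
{\itshape Let $|I|=k\ge1$, and let $\SG_I$ be the symmetric group of $I$. Then $\xi\mapsto y_{\xi,I}$ is an isomorphism from $(\g^{-k})^\vee$ onto $(\z_I^\vee\,\alpha_I)^{\SG_I}$.}

\begin{proof}
We must show that the coefficient of $dx_I$ identifies the sign-isotypic part of $\z_I$ with $\g^{-k}$. The $j$-forms of multidegree $\sum_{i\in I}e_i$ form the representation induced from $\mathrm{sgn}\otimes 1$ on $\SG_j\times\SG_{k-j}$. It contains the sign representation once if $j\in\{k-1,k\}$, and not at all otherwise. So the sign-isotypic forms are spanned by $dx_I$ and a $(k-1)$-form $\eta$ with $d\eta=dx_I$, namely the contraction of $dx_I$ with $\frac1k\sum x_i\partial_i$.

An element $dx_I\otimes v+\eta\otimes v'$, with $v\in\g^{-k}$ and $v'\in\g^{-k+1}$, is a cocycle exactly when $v'=(-1)^{k+1}\delta v$. Thus $v$ is arbitrary and determines $v'$. This includes the case $k=1$, where $\g^0=0$.
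\end{proof}

\subsection{Proof of Proposition \ref{key}}
Give the dual of each homogeneous piece of $\m$ the multidegree of that piece. The differential of $C^*(\m)$ preserves multidegrees. Since $\alpha_i^2=0$, all coordinates of a multidegree which occurs in $C^*(\m)$ are $\ge-1$. On the $\{\pm1\}^m$-invariants they are even, and hence $\ge0$. So the projection of these invariants onto the subalgebra $R$ of multidegree $0$ is multiplicative. Consequently $R^{\SG_m}$ is a retract of $C^*(\m)^G$. It remains to show that $\varphi\colon B_m(\g)\to R^{\SG_m}$ is bijective.

We have
\[
R=\bigoplus_{\{I_1,\dots,I_r\}}(\z_{I_1}^\vee\alpha_{I_1})\otimes\dots\otimes(\z_{I_r}^\vee\alpha_{I_r}),
\]
where the sum runs over all sets of pairwise disjoint non-empty subsets of $\{1,\dots,m\}$. The group $\SG_m$ permutes the summands. The component of an invariant element in the displayed summand is fixed by $\prod_j\SG_{I_j}$. By Lemma \ref{sign}, $R^{\SG_m}$ therefore lies in the span $R'$ of the products
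\begin{equation}\label{prod}
y_{\xi_1,I_1}\cdots y_{\xi_r,I_r}\qquad(I_1,\dots,I_r\text{ pairwise disjoint}).
\end{equation}
A product of this shape with two overlapping subsets is zero. Hence the $\SG_m$-average of \eqref{prod} is a non-zero rational multiple of $\varphi(\xi_1\cdots\xi_r)$, and $\varphi$ is surjective.

Since $y_{\xi,I}$ and $\xi$ have the same degree, there is a linear map $R'\to B_m(\g)$ which sends \eqref{prod} to $\xi_1\cdots\xi_r$. Its composite with $\varphi$ multiplies a monomial of weight $\le m$, up to sign, by the number of possible tuples $(I_1,\dots,I_r)$. This number is positive, so $\varphi$ is injective. \qed

\section{Coverings of resolved quotients}\label{sec-cov}
\subsection{}\label{facts}
We use the following known results. Since $K$ has characteristic $0$, they hold for every integer $n\ge 1$.
\begin{itemize}
\item[(a)] For a variety $P$ over $C$, analytification is an equivalence on finite \'etale coverings \cite{Lu} and an isomorphism on cohomology with coefficients in $\Z/n$ (\cite{Be}, \cite[\S3.8]{Hu}).
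\item[(b)] Let $\mathsf F$ be a nowhere dense closed analytic subset of a smooth rigid space $\W$. Restriction of finite \'etale coverings to $\W\setminus\mathsf F$ is fully faithful. It is an equivalence if $\mathsf F$ has codimension $\ge2$ \cite[\S2]{Ha}.
\item[(c)] If moreover $\mathsf F$ is smooth of codimension $\ge c$, then $H^i_{\mathsf F}(\W,\Z/n)=0$ for $i<2c$ \cite[\S3.9]{Hu}.
\item[(d)] A reduced quasi-compact separated rigid space can be made smooth by finitely many blow-ups whose centers lie over its singular locus \cite{Te}.
\end{itemize}

\subsection{}\label{setting}
Let $\W$ be a geometrically connected smooth proper rigid space over $K$, with an action of a finite group $G$ for which the quotient $\W/G$ exists. The fixed loci of subgroups of $G$ are smooth. Assume that each $g\neq1$ has fixed locus of codimension $\ge2$, and let $\U$ be the complement of these fixed loci. Let $\X\to\W/G$ be a finite composite of blow-ups with centers away from $\U/G$, such that $\X$ is smooth. Then $\X$ is proper and geometrically connected.

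The next lemma adapts to this setting a familiar argument for quotient singularities (compare \cite{Ar} and \cite[\S7]{Ko1}).

\subsection{Lemma}\label{cover}
{\itshape Let $\Y\to\X_C$ be a finite \'etale covering. Its pull-back to $\U_C$ extends to a $G$-equivariant finite \'etale covering $\Y'\to\W_C$ with the following properties.
\begin{enumerate}
\item Every involution $g\in G$ acts trivially on the fibers of $\Y'$ over its fixed points.
\item If $\Y'$ is equivariantly a disjoint union of copies of $\W_C$, then $\Y$ is trivial.
\end{enumerate}}

\begin{proof}
The extension and (2) follow from \ref{facts} (b). For (1), let $\W'$ be the blow-up of $\W_C$ along the fixed locus $\mathsf F$ of $g$. Since $g$ acts by $-1$ on the normal bundle, it fixes the exceptional divisor $\mathsf E$ pointwise, and $\W'/\langle g\rangle$ is smooth.

On a smooth connected space, a non-zero coherent ideal is invertible outside codimension $2$. So the map $\W'/\langle g\rangle\to\W_C/G$ lifts to $\X_C$ on an open subset whose preimage $\W''\subset\W'$ contains $\U_C$ and meets every component of $\mathsf E$. The pull-backs of $\Y$ and of $\Y'$ to $\W''$ agree over $\U_C$. By \ref{facts} (b) they are $g$-equivariantly isomorphic.

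The first of them comes from $\W''/\langle g\rangle$, so $g$ acts trivially on its fibers over $\mathsf E\cap\W''$. Hence $g$ acts trivially on a fiber of $\Y'$ over each connected component of $\mathsf F$, and therefore on all fibers over $\mathsf F$.
\end{proof}

\section{Realization}\label{sec-real}
\subsection{}
We now pass from Lie algebras to rigid spaces.

\subsection{Theorem}\label{main1}
{\itshape Let $S$ be a simply connected finite CW complex. There is a simply connected smooth proper rigid space $\X$ over $K$ such that $\RG(S,\Q)$ is a retract of $\RG(|\X_C|,\Q)$, and $\RG(S,\Q_\ell)$ is a retract of $\RG(\X_C,\Q_\ell)$ for every prime $\ell$.}

\subsection{}\label{affine}
Take $m\ge\max(2,\dim S)$, take $\g$ as in Lemma \ref{model}, and form $\m$, $G$ and $D$ as in \S\ref{sec-lie}. Let $M$ be the unipotent group over $\Q$ with Lie algebra $\m$.

An invertible derivation gives an affine structure, by a construction which goes back to Scheuneman \cite{Sn}. Namely, $M\rtimes G$ acts on the Lie algebra $\m\rtimes\Q D$ and preserves the hyperplane $D+\m$. Identifying this hyperplane with $\m$, we obtain an affine action
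\[
\gamma(v)=\lin(\gamma)v+b(\gamma),
\]
in which $G$ acts linearly and $\lin=\Ad$ on $M$. If $v$ is central, then $\exp v$ is the translation by $-Dv$. Since $D$ is invertible, induction along the upper central series shows that $M$ acts simply transitively.

Let $\Gamma\subset M(\Q)$ be generated by the exponentials of the elements in Lemma \ref{props} (2). It is Zariski dense in $M$ and normalized by $G$. The entries of a finitely generated group of unipotent rational matrices have bounded denominators. So $\Gamma$ is discrete, and hence cocompact in $M(\R)$ \cite[Chapter II]{Ra}. Put
\[
\Delta=\Gamma\rtimes G,\qquad N=\m_\R/\Gamma,\qquad \Sigma=N/G .
\]
Let $\Lambda\subset\m$ be the subgroup generated by the orbit $\Delta\cdot0$. It has bounded denominators and spans $\m$, so it is a lattice. The formula $\lin(\gamma)b(\gamma')=b(\gamma\gamma')-b(\gamma)$ shows that $\lin(\Delta)$ preserves it.

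\subsection{Lemma}\label{invol}
{\itshape The group $\Delta$ is generated by involutions. The lattice $\Lambda$ is generated by vectors $\lambda$ such that $\lin(\tau)\lambda=-\lambda$ for some involution $\tau\in\Delta$.}

\begin{proof}
The group $G$ is generated by involutions. If an involution $g\in G$ sends $v$ to $-v$, then $\exp v$ is the product of the involutions $(\exp v)g$ and $g$. This proves the first claim. It follows that every point of $\Delta\cdot 0$ is a sum of vectors $\tau(w)-w$, with $w\in\Delta\cdot0$ and $\tau$ an involution. Such a vector is sent to its negative by $\lin(\tau)$.
\end{proof}

\subsection{Lemma}\label{sigma}
{\itshape The algebra $\RG(S,\Q)$ is a retract of $\RG(\Sigma,\Q)$.}

\begin{proof}
The algebraic de Rham complex $\Omega_M$ of $M$ is a $\Delta$-equivariant resolution of $\Q$, and its $\Gamma$-invariants are $C^*(\m)$. This gives $G$-equivariant morphisms of algebras
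\[
C^*(\m)\longrightarrow(\Omega_M)^{h\Gamma}\xleftarrow{\ \sim\ }\Q^{h\Gamma}\simeq\RG(N,\Q).
\]
After tensoring with $\R$, the composite becomes the inclusion of the invariant forms into the de Rham complex of the nilmanifold $N$. This is a quasi-isomorphism by Nomizu's theorem \cite{No}. Hence
\[
\RG(\Sigma,\Q)\simeq\RG(N,\Q)^{hG}\simeq C^*(\m)^G.
\]
Now apply Lemma \ref{model} and Proposition \ref{key}.
\end{proof}

\subsection{}\label{space}
Let $T$ be the split torus over $K$ with cocharacter lattice $\Lambda$. We write $z^\lambda$ for the value of $\lambda\in\Lambda$ at $z$. Choose $q\in K$ with $0<|q|<1$, and let $\Delta$ act on $T$ by
\[
\gamma(t)=q^{b(\gamma)}\cdot\lin(\gamma)(t).
\]
The tropicalization map $\trop\colon T^\an\to\m_\R$, normalized by $\trop(q^\lambda)=\lambda$, is equivariant. We form the quotients
\[
\W=T^\an/\Gamma,\qquad \W/G=T^\an/\Delta
\]
by the usual gluing over an integral affine manifold (compare \cite{KS}).

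In detail, each $w\in\m_\R$ lies in the interior of a small rational polytope $\Pi$ which is stable under the finite stabilizer $\Delta_w$ and disjoint from its other translates. The affinoids $\trop^{-1}(\Pi)$ and $\trop^{-1}(\Pi)/\Delta_w$ are charts for $\W$ and $\W/G$. Both quotients are separated, because $\Delta$ acts properly on $\m_\R$. Finitely many charts suffice, and each lies in the interior of a slightly larger one. So both quotients are proper, and $\W$ is smooth.

Let $\gamma\in\Gamma$ and $1\ne g\in G$. The maps $\lin(\gamma g)$ and $g$ agree on the graded pieces of the lower central series of $\m$, so they have the same eigenvalues. By Lemma \ref{props} (3), the fixed locus of $\gamma g$ in $T$ has codimension $\ge m+2$. The same then holds for the fixed locus of $g$ in $\W$.

Let $\X\to\W/G$ be a resolution as in \ref{facts} (d). We are now in the setting of \ref{setting}, and we keep the notation $\U$.

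\subsection{Proposition}\label{sc}
{\itshape The space $\X$ is simply connected.}

\begin{proof}
Let $\Y\to\X_C$ be a finite \'etale covering, and take $\Y'$ as in Lemma \ref{cover}. By \ref{facts} (a), the pull-back of $\Y'$ to $T_C^\an$ comes from a $\Delta$-equivariant finite \'etale covering $Y\to T_C$. Since $\Gamma$ is torsion-free, an involution $\tau\in\Delta$ maps to an involution in $G$. So $\tau$ acts trivially on the fibers of $Y$ over its fixed points. It has at least one fixed point, namely $t_\tau=(\sqrt q)^{b(\tau)}$.

The covering $Y$ corresponds to a finite set with an action of $\Lambda$. Suppose that $\lin(\tau)\lambda=-\lambda$. The map
\[
\Gm\longrightarrow T_C,\qquad z\longmapsto t_\tau z^\lambda
\]
intertwines $z\mapsto z^{-1}$ with $\tau$. On the pull-back of $Y$, the inversion acts trivially over $z=\pm1$. Hence this pull-back descends to a finite \'etale covering of $\Gm/(z\sim z^{-1})=\mathbb A^1_C$, and is trivial. Thus $\lambda$ acts trivially. By Lemma \ref{invol}, $Y=T_C\times F$ for a finite set $F$.

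The group $\Delta$ acts on $F$. Every involution acts trivially, because it has a fixed point in $T_C$. By Lemma \ref{invol} again, $\Delta$ acts trivially. Lemma \ref{cover} (2) now shows that $\Y$ is trivial.
\end{proof}

\subsection{Lemma}\label{tower}
{\itshape The morphism $\RG(N,\Q_\ell)\to\RG(\W_C,\Q_\ell)$ induced by $\trop$ has a $G$-equivariant left inverse as a morphism of algebras.}

\begin{proof}
Choose $q_n\in C$ with $q_0=q$ and $q_{n+1}^\ell=q_n$. Construct $\W_n\to N$ over $C$ as in \ref{space}, with $q_n$ in place of $q$. The $\ell$-th power map of $T$ induces $G$-equivariant maps $\W_{n+1}\to\W_n$ over $N$. There are spectral sequences
\[
H^i\bigl(\Gamma,H^j(T_C^\an,\Z/\ell^k)\bigr)\Longrightarrow H^{i+j}(\W_n,\Z/\ell^k).
\]
By \ref{facts} (a), the transition maps act on the $j$-th row by $\ell^j$. Only the row $j=0$ survives in the limit over $n$. So the composite
\[
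\RG(N,\Z/\ell^k)\longrightarrow\RG(\W_C,\Z/\ell^k)\longrightarrow\varinjlim_n\RG(\W_n,\Z/\ell^k)
\]
is an equivalence of $E_\infty$-algebras with $G$-action. Take the limit over $k$ and invert $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
By Proposition \ref{sc}, only the two retractions remain to be constructed.

The monomial norms form a continuous $\Delta$-equivariant section of $\trop\colon|T_C^\an|\to\m_\R$. They lie on no proper algebraic subset of $T_C$. So they give a continuous map $\Sigma\to|\U_C/G|\subset|\X_C|$, which is a section of
\[
|\X_C|\longrightarrow|\W_C/G|\longrightarrow\Sigma.
\]
Thus $\Sigma$ is a topological retract of $|\X_C|$, and Lemma \ref{sigma} gives the first retraction.

For the second, take all cochains with coefficients in $\Q_\ell$. There is a commutative square
\[
\begin{array}{ccc}
\RG(\Sigma)&\longrightarrow&\RG(\X_C)\\[2pt]
{\scriptstyle f}\big\downarrow&&\big\downarrow\\[2pt]
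\RG(\W_C)^{hG}&\xrightarrow{\ \rho\ }&\RG(\U_C)^{hG}.
\end{array}
\]
By Lemmas \ref{sigma} and \ref{tower}, there are morphisms $\iota\colon\RG(S)\to\RG(\Sigma)$ and $r\colon\RG(\W_C)^{hG}\to\RG(S)$ with $rf\iota=\mathrm{id}$. It suffices to factor $r$ through $\rho$.

The complement of $\U$ is a finite union of smooth subspaces of codimension $\ge m+2$, all of whose intersections are smooth. By \ref{facts} (c) and Mayer--Vietoris, $\rho$ is an isomorphism on $H^i$ for $i\le m+1$. Therefore $\rho$ has a relative Sullivan model whose new generators have degree $\ge m+1$ \cite[\S14]{FHT}. The obstruction to extending $r$ over such a generator lies in $H^i(S,\Q_\ell)$ for some $i\ge m+2$. These groups vanish, so $r$ extends. \qed

\subsection{Corollary}\label{massey}
{\itshape For every $n\ge3$ there is a simply connected smooth proper rigid space $\X$ over $K$ such that $\RG(|\X_C|,\Q)$ and all the $\RG(\X_C,\Q_\ell)$ have an $n$-fold Massey product which is defined and does not contain $0$.}

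\begin{proof}
Let $S$ be obtained from a wedge of $n$ three-spheres by attaching a $(2n+2)$-cell along the Whitehead product $[\iota_1,[\iota_2,\dots,[\iota_{n-1},\iota_n]\cdots]]$. It is classical that the Massey product of the $n$ dual classes in $H^3(S)$ consists of a single non-zero class, over any field of characteristic $0$. Apply Theorem \ref{main1} to $S$. The inclusion of the retract carries a defining system to a defining system. The retraction shows that the resulting product does not contain $0$.
\end{proof}

\section{The smallest dimension}\label{sec-dim}
\subsection{}
The spaces of \S\ref{sec-real} have large dimension. To reach the sharp bound, we replace $\W$ by a bundle of Tate curves over a threefold.

\subsection{Theorem}\label{main2}
{\itshape Let $\ell$ be a prime. If $\X$ is a simply connected smooth proper rigid space of dimension $\le3$ over $K$, then $\RG(\X_C,\Q_\ell)$ is formal. For every $d\ge4$ there is a simply connected smooth proper rigid space of dimension $d$ over $K$, independent of $\ell$, which has a non-trivial triple Massey product of classes in $H^2(\X_C,\Q_\ell)$.}

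\subsection{Proof of the first assertion}
This is the algebraic form of a result of Neisendorfer and Miller \cite{NM}. We give the argument because our coefficient field is $\Q_\ell$. The ring $H=H^*(\X_C,\Q_\ell)$ is finite-dimensional and satisfies Poincar\'e duality (\cite{Hu}, \cite{Sc}, \cite{LRZ}), and $H^1=0$. Let $A=\bigwedge V$ be a minimal model of $\RG(\X_C,\Q_\ell)$. Then $A^1=0$, $A^2=V^2=H^2$ and $A^3=V^3$. We need a multiplicative graded linear map $\psi\colon A\to H$ which sends each cocycle to its class. If $\dim\X\le2$, then $H^3=0$, and any graded linear extension of the class map is multiplicative.

Let $\dim\X=3$, so that $H^5=0$. Write $V^3=V'\oplus V''$, where $V'$ is the space of cocycles. Since $d\colon V''\to\Sym^2V^2$ is injective, $d$ is injective on $V^3\cdot V''$. We can therefore extend the class map to $\psi\colon A^6\to H^6$ so that it kills $V^3\cdot V''$. Put $\psi(V'')=0$. On $A^4$, define $\psi$ by Poincar\'e duality, requiring $\psi(a)h=\psi(ah)$ for all $h\in V^2$. On cocycles this is the class map.

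Multiplicativity has to be checked only in the bidegrees $(2,2)$, $(2,4)$ and $(3,3)$. In the first it holds because $V^2$ consists of cocycles, and in the other two it holds by construction. \qed

\subsection{}
Let $\sigma$ act on $(\PP^1)^4$ by the permutation $(12)(34)$. The $\sigma$-invariant forms of multidegree $(1,1,1,1)$ have no common zero. So a general one, say $f$, with rational coefficients defines a smooth threefold $B$, and the fixed locus of $\sigma$ on $B$ is a curve. By the Lefschetz theorems, $B(\mathbb C)$ is simply connected and the four hyperplane classes $h_i$ form a basis of its integral $H^2$. Put
\[
s=h_1+h_2,\quad t=h_3+h_4,\quad a=h_1-h_2,\quad b=h_3-h_4,\quad c=a+b .
\]

Let $P$ be the quotient of $\{f=0\}\subset(\mathbb A^2\setminus0)^4$ by the subtorus $\{z_1z_3=z_2z_4\}$ of $\Gm^4$. It is a $\Gm$-torsor over $B$ with Chern class $c$, for a suitable identification of the quotient torus with $\Gm$. The involution $\sigma$ acts on $P$ and inverts $\Gm$. Since $c$ is indivisible, $P$ is geometrically simply connected.

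\subsection{Lemma}\label{ring}
{\itshape In $H^*(B_C,\Q_\ell)$ we have
\[
s^2=-ca,\qquad st=-c^2,\qquad sa=0,\qquad ta=ct.
\]
On $P_C$, every element $\mu$ of the Massey product $\langle s,s,t\rangle$ satisfies $\mu a\ne0$.}

\begin{proof}
From $h_i^2=0$ we get $s^2=-a^2$, $t^2=-b^2$ and $sa=tb=0$. The product of three distinct $h_i$ has degree $1$ on $B$. Hence $ab$ and $st-s^2-t^2$ pair to zero with every $h_i$, and they vanish by Poincar\'e duality. The four relations follow.

The cochains of $P_C$ can be computed on the complex points. Since $B$ is formal \cite{DGMS}, a model for them is $H^*(B)\otimes\bigwedge(\theta)$ with $d\theta=c$. There $s^2=-d(\theta a)$ and $st=-d(\theta c)$. So one element of $\langle s,s,t\rangle$ is $\pm\theta(at-sc)$. Its product with $a$ is $\pm\theta a^2t$. This is non-zero in $H^7=\theta H^6(B)$, because $a^2t$ has degree $-4$.

Any other element of the Massey product differs from this one by an element of $sH^3+tH^3$. Multiplication by $a$ kills that subspace, since $sa$ and $ta$ vanish on $P_C$.
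\end{proof}

\subsection{Proof of the second assertion}
It is enough to treat $d=4$, because $\X$ is a retract of $\X\times\PP^{d-4}$ and the two spaces have the same finite \'etale coverings.

Put $\W=P_K^\an/q^\Z$. It is a bundle of Tate curves over $B_K^\an$, so it is smooth and proper of dimension $4$. The involution $\sigma$ acts on $\W$ with fixed locus of dimension $1$. Let $\W'$ be the blow-up of this locus, and put $\X=\W'/\langle\sigma\rangle$. Then $\X$ is smooth, and it is the blow-up of $\W/\langle\sigma\rangle$ along its singular locus. So Lemma \ref{cover} applies.

By \ref{facts} (a), a finite \'etale covering of $\X_C$ gives a trivial covering of $P_C^\an$. The group $q^\Z\rtimes\langle\sigma\rangle$ permutes its sheets. This group is generated by the involutions $\sigma$ and $q\sigma$. Both have fixed points, because they invert $\Gm$ on the fiber over a fixed point of $B_C$. By Lemma \ref{cover} they preserve every sheet, and $\X$ is simply connected.

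We detect the Massey product by multiplying with a class which kills its indeterminacy, as in \cite{Ta}. Let $\pi\colon P_C^\an\to\W_C$ be the projection, and let $u\in H^1(\W_C,\Q_\ell)$ be the class of this $\Z$-covering. The element $q$ acts trivially on the cohomology of $P_C$. So the spectral sequence of the covering shows, for $y\in H^*(\W_C,\Q_\ell)$, that
\begin{equation}\label{wang}
uy\ne0\quad\Longleftrightarrow\quad\pi^*y\ne0 .
\end{equation}

On $\W_C$, the line bundle with Chern class $c$ is given by the constant factor of automorphy $q^{\pm1}$. It has roots of every order, so $c=0$ on $\W_C$. By Lemma \ref{ring}, the classes $s^2$, $st$, $sa$ and $ta$ vanish on $\W_C$. Put $e=au$. Then $\langle s,s,t\rangle$ is defined on $\W_C$, and $se=te=0$. Hence $\langle s,s,t\rangle e$ consists of a single class. This class is non-zero by \eqref{wang} and Lemma \ref{ring}. It remains non-zero on $\W'_C$ by the blow-up formula \cite{LRZ}.

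The involution $\sigma$ fixes $s$ and $t$, and it changes the signs of both $a$ and $u$. So $s$, $t$ and $e$ lie in $H^*(\X_C,\Q_\ell)=H^*(\W'_C,\Q_\ell)^\sigma$, and $\langle s,s,t\rangle$ is defined on $\X_C$. If it contained $0$, the single class $\langle s,s,t\rangle e$ on $\W'_C$ would vanish, which is a contradiction. \qed

\subsection{}
Theorem \ref{main1} produces retracts. We do not know whether $\X$ can be chosen so that $|\X_C|$ is homotopy equivalent to $S$, even rationally.

\end{document}
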